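\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\numberwithin{equation}{section}
\newcommand{\Rn}{\mathcal R}
\newcommand{\K}{\mathcal K}
\newcommand{\Pa}{\mathcal P}
\newcommand{\J}{\mathcal J}
\newcommand{\ba}{\mathbf a}
\newcommand{\sh}{\mathsf s}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\id}{id}

\begin{document}

\title{Optimal regularity in the rigidity of critical circle maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the exact smoothness of the conjugacy between two $C^r$ critical circle maps with the same odd criticality and the same rotation number of bounded type. For $r$ in an interval $(2,r_0]$, the best H\"older exponent of its derivative is given by an explicit formula. The formula is an upper bound for every $r$, and it shows that no single exponent serves all rotation numbers of bounded type. For typical numbers of bounded type, including all quadratic irrationals, we identify the best exponent for every $r$, and we prove that each finite order of smoothness is governed by finitely many continuous invariants.
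\end{abstract}

\maketitle

\section{Introduction}

A rigidity theorem asserts that a conjugacy, known at first only to be continuous, is in fact smooth. For circle diffeomorphisms one also knows how smooth it is. Suppose that the rotation number is of \emph{bounded type}, that is, irrational with bounded partial quotients. By the work of Herman \cite{He1}, Yoccoz \cite{Yo1} and Khanin--Teplinsky \cite{KT}, the conjugacy to the rotation is $C^{1+\eps}$ for a $C^{2+\eps}$ diffeomorphism ($0<\eps<1$), and $C^\infty$ for a $C^\infty$ one. This article takes up the same question in the presence of a critical point.

Fix an odd integer $d\ge3$, and let $Q(x)=x^d$ and $S^1=\mathbb R/\mathbb Z$. For $2<r\le\infty$, a \emph{$C^r$ critical circle map} is an orientation-preserving $C^r$ homeomorphism $f$ of $S^1$ whose only critical point is $0$, and such that near $0$
$$f=\psi\circ Q\circ\phi,$$
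where $\phi,\psi$ are increasing $C^r$ local diffeomorphisms and $\phi(0)=0$. For each irrational $\rho$, the family $x\mapsto t+c_d\int_0^x\sin^{d-1}(\pi s)\,ds$, with $c_d$ chosen to give degree one, contains exactly one circle map with rotation number $\rho$. We denote it by $f_\rho$.

Two critical circle maps $f,g$ with the same irrational rotation number are conjugate by a unique orientation-preserving homeomorphism $h$ fixing $0$ \cite{Yo2}. For real-analytic maps of bounded type, de Faria and de Melo \cite{FM1,FM2} proved that $h$ is $C^{1+\alpha}$. The smooth case was settled in \cite{GM}:

\begin{maintheorem}[Guarino--de Melo]\label{A}
If $f$ and $g$ are $C^3$ critical circle maps with the same rotation number of bounded type, then $h$ is a $C^{1+\alpha}$ diffeomorphism for some $\alpha>0$.
\end{maintheorem}

Guarino, Martens and de Melo \cite{GMM} later obtained $C^1$ rigidity for $C^4$ maps with any irrational rotation number, and $C^{1+\alpha}$ rigidity for almost every one. They left open the case of maps less smooth than $C^3$. Gorbovickis and Yampolsky treated exponents close to odd integers \cite{GY1} and maps with several critical points \cite{GY2}. These results give some positive $\alpha$ without identifying it, and they do not address higher derivatives. Pinto and Rand \cite{PR} showed that rapid convergence of renormalization yields higher smoothness, and de la Llave and Petrov \cite{LP} studied the regularity of $h$ numerically.

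Allowing $\alpha$ to exceed $1$, we put
$$\reg(f,g)=\sup\{\alpha: h\text{ is a }C^{1+\alpha}\text{ diffeomorphism}\}.$$
Let $\alpha^*(\rho,r)$ be the infimum of $\reg(f,g)$ over all pairs of $C^r$ critical circle maps with rotation number $\rho$. Thus $\alpha^*(\rho,3)$ is the best exponent in Theorem \ref{A}.

Let $q_n$ be the denominators of the convergents of $\rho$, and let $I_n$ be the arc between $0$ and $f^{q_n}(0)$. The arcs $f^j(I_n)$, $0\le j<q_{n+1}$, and $f^j(I_{n+1})$, $0\le j<q_n$, are the atoms of the \emph{dynamical partition} $\Pa_n$. Define
$$m_n(f)=\min_{I\in\Pa_n}|I|,\qquad S_n(f,t)=\sum_{I\in\Pa_n}|I|^t,\qquad
\alpha(\rho,r)=\liminf_{n\to\infty}\frac{\log S_n(f_\rho,r-1)}{\log m_n(f_\rho)},$$
and $\alpha(\rho,\infty)=\infty$.

\begin{maintheorem}[The sharp exponent]\label{B}
There are constants $r_0>2$ and $H>0$, depending only on $d$, such that for every $\rho$ of bounded type and every $r\in(2,\infty)$:
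\begin{enumerate}
\item $\alpha^*(\rho,r)>0$, and $\alpha^*(\rho,r)\ge\alpha(\rho,r)$ if $r\le r_0$.
\item There is a $C^r$ critical circle map $g$ with rotation number $\rho$ and $\reg(f_\rho,g)\le\alpha(\rho,r)$.
\item $\alpha(\rho,r)\le H(r-2)\big/\limsup_n\frac1n\log q_n$.
\end{enumerate}
In particular $\alpha^*(\rho,r)=\alpha(\rho,r)$ for $2<r\le r_0$.
\end{maintheorem}

For $\rho=[a,a,\dots]$ we get $\alpha^*(\rho,3)\le H/\log a$. The exponent in Theorem \ref{A}, which is called universal in \cite{GM}, can therefore be chosen independently of the maps but not of the rotation number.

Our second result covers all degrees of smoothness. We call a family of $C^r$ critical circle maps \emph{bounded} if the data $f,\phi,\psi$ satisfy uniform $C^r$ bounds (see Section \ref{partitions}).

\begin{maintheorem}[Smooth classification]\label{C}
There is a set $\mathcal E$ of numbers of bounded type, containing all quadratic irrationals and having full measure for every Gauss-invariant probability carried by the numbers of bounded type, with the following property. To each $\rho\in\mathcal E$ there correspond a sequence $0<\alpha_1\le\alpha_2\le\cdots$ (possibly finite or empty), with $\alpha_j\ge cj$ for some $c>0$, and real-valued functions $\mathcal I_j$ such that:
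\begin{enumerate}
\item If $\alpha_j<\alpha(\rho,r)$, then $\mathcal I_j$ is defined on all $C^r$ critical circle maps with rotation number $\rho$. It is continuous under uniform convergence in bounded families, and it is not constant on the real-analytic maps.
\item If $f,g$ are two such $C^r$ maps, $2<r\le\infty$, and $0<\alpha\le\alpha(\rho,r)$, then
$$\reg(f,g)\ge\alpha\iff \mathcal I_j(f)=\mathcal I_j(g)\ \text{ for all $j$ with }\alpha_j<\alpha .$$
\end{enumerate}
\end{maintheorem}

Put $\alpha_1=\infty$ if the sequence is empty. By Theorem \ref{C}, $\alpha_1$ is the best exponent for real-analytic maps. Together with Theorem \ref{B}(2) this gives
$$\alpha^*(\rho,r)=\min\{\alpha(\rho,r),\alpha_1\}\qquad\text{for all }\rho\in\mathcal E\text{ and }2<r\le\infty .$$
Moreover, for $C^\infty$ maps $\reg(f,g)$ takes values in the discrete set $\{\alpha_j\}\cup\{\infty\}$, and the $\mathcal I_j$ form a complete system of invariants of $C^\infty$ conjugacy. We do not prove that $r_0\ge3$, nor that the sequence $(\alpha_j)$ is non-empty; see Section \ref{final}.

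We now outline the proofs. As in \cite{MP} and \cite{GM}, the renormalizations of a smooth map are shadowed by real-analytic commuting pairs. We make the shadowing error essentially $S_n(f,r-1)$. To keep this precision we need to know that renormalization contracts \emph{small} distances at the full analytic rate. We prove this by amplifying the difference of two pairs inside their topological class, which is possible because that class is almost flat. The order structure behind the flatness is also central in \cite{GMM}. An error at level $n$ is then felt equally on all atoms of $\Pa_n$, and it does the most damage on the shortest one. This explains the formula for $\alpha(\rho,r)$.

The examples in Theorem \ref{B}(2) are limits of smooth conjugates, in the spirit of Anosov and Katok \cite{AK}. The invariants of Theorem \ref{C} are the coefficients of the renormalization orbit along the Oseledets spaces of the linearized operator, taken modulo changes of coordinates.

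The article is organized as follows. Section \ref{reduction} reduces Theorem \ref{B}(1) to a rate of convergence (Theorem \ref{D}) and a regularity criterion (Proposition \ref{criterion}). Section \ref{pairs} sets up renormalization. Theorem \ref{D} is proved in Section \ref{contraction}, and Proposition \ref{criterion} in Section \ref{regularity}. Section \ref{examples} constructs the examples, and Section \ref{classification} proves Theorem \ref{C}. Two technical lemmas are proved in the appendices.

\section{A first reduction}\label{reduction}

The renormalization operator $\Rn$ and the uniform distance $d_0$ are defined in Section \ref{pairs}. The only result on convergence of renormalization that we use is the following one, due to de Faria--de Melo \cite{FM2}, Yampolsky \cite{Ya1,Ya2} and Khmelev--Yampolsky \cite{KY}. It is stated in this form in \cite[Section 2]{GM} and \cite[Section 2]{GMM}.

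\begin{theorem}\label{analytic}
There is $\lambda=\lambda(d)\in(0,1)$ with the following property. For every $C^\omega$-compact set of real-analytic critical commuting pairs of criticality $d$ there is $C$ such that $d_0(\Rn^n\zeta,\Rn^n\zeta')\le C\lambda^n$ for all $n$, whenever $\zeta,\zeta'$ belong to the set and have the same irrational rotation number.
\end{theorem}

In the next two statements $2<r<\infty$, and $f,g$ range over a bounded family of $C^r$ maps with a given rotation number $\rho$ of bounded type. Constants are uniform on the family.

\begin{maintheorem}\label{D}
For every $\gamma<1$ and $\Lambda>\lambda$ there is $C$ such that, for all large $n$,
$$d_0(\Rn^nf,\Rn^nf_\rho)\le C\sum_{k=0}^n\Lambda^{n-k}S_k(f,r-1)^\gamma .$$
\end{maintheorem}

\begin{prop}\label{criterion}
If $d_0(\Rn^nf,\Rn^ng)$, $S_n(f,r-1)$ and $S_n(g,r-1)$ are all $O(m_n(f)^\alpha)$, where $\alpha>0$, then $h$ is a $C^{1+\alpha'}$ diffeomorphism for every $\alpha'<\alpha$, with uniform bounds.
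\end{prop}

\begin{proof}[Proof of Items (1) and (3) of Theorem \ref{B}]
By the real bounds (Section \ref{partitions}), $m_n(f)$ and $S_n(f,r-1)$ lie between two decaying exponentials. Hence Theorem \ref{D} and Proposition \ref{criterion} show that $f$ is $C^1$ conjugate to $f_\rho$. It follows that
\begin{equation}\label{comparable}
m_n(f)\asymp m_n:=m_n(f_\rho),\qquad S_n(f,r-1)\asymp S_n:=S_n(f_\rho,r-1),
\end{equation}
uniformly on bounded families. A second application gives a positive exponent that does not depend on $f$. So $\alpha^*(\rho,r)>0$.

Next consider $f_\rho$. An atom of $\Pa_n$ either persists in $\Pa_{n+1}$ or splits into $a+1$ atoms, with relative lengths $p_1,\dots,p_{a+1}$ in their natural order. By Yoccoz's lemma on almost parabolic maps \cite[Section 4.1]{FM1} and the Koebe principle, for large $n$ we have
$$p_i\le K\min\{i,a+2-i\}^{-2},\qquad K=K(d).$$
Hence $-\sum p_i\log p_i\le H$ for some $H=H(d)$. By Jensen's inequality $\sum p_i^{r-1}\ge e^{-H(r-2)}$, and therefore
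\begin{equation}\label{slow}
S_{n+1}\ge e^{-H(r-2)}S_n\qquad\text{for large }n.
\end{equation}
Since $m_n\le1/q_n$, Item (3) follows.

Finally put $r_0=2+H^{-1}\log(1/\lambda)$. If $r\le r_0$, then \eqref{slow} gives $\lambda^{n-k}S_k\le CS_n$ for $k\le n$. Taking $\gamma$ close to $1$ and $\Lambda$ close to $\lambda$ in Theorem \ref{D}, we get $d_0(\Rn^nf,\Rn^ng)=O(e^{\eps n}S_n)$ for every $\eps>0$. This is $O(m_n^\alpha)$ for every $\alpha<\alpha(\rho,r)$, and Proposition \ref{criterion} applies.
\end{proof}

From now on all partial quotients are at most some $B$. The letters $C,c>0$ and $\theta\in(0,1)$ denote constants that may depend on $B$, on the bounded families at hand and on fixed parameters, but never on the level $n$. We write $x\asymp y$ for $cx\le y\le Cx$.

We often use the two-constants theorem in the following form. Let $u$ be holomorphic and bounded by $C$ on a fixed neighbourhood of an interval $I$. For every $\gamma<1$ there is $\delta>0$ such that
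\begin{equation}\label{two}
|u|\le C'\big(\sup\nolimits_I|u|\big)^\gamma\quad\text{on the complex $\delta$-neighbourhood of }I.
\end{equation}

\section{Renormalization of critical commuting pairs}\label{pairs}

\subsection{Dynamical partitions}\label{partitions}
We call $(\phi,\psi)$ a \emph{chart} for $f$. A family of $C^r$ maps with charts is \emph{bounded} if, for some $A$:
\begin{itemize}
\item $f=\psi\circ Q\circ\phi$ on $(-1/A,1/A)$;
\item $f$, $\phi^{\pm1}$ and $\psi^{\pm1}$ have $C^r$ norm at most $A$;
\item $Df\ge1/A$ outside $(-1/2A,1/2A)$.
\end{itemize}
It is a \emph{bounded analytic family} if these maps also have uniformly bounded holomorphic extensions to neighbourhoods of fixed size.

\begin{theorem}[Herman--\'Swi\c atek]\label{real}
For $f$ in a bounded family, the homeomorphism $\varphi$ defined by $\varphi(0)=0$ and $\varphi(t+\rho)=f(\varphi(t))$ is uniformly quasisymmetric.
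\end{theorem}

See \cite{He2,Sw,Pe}. The proof uses only the cross-ratio inequality, which holds uniformly for $C^2$ diffeomorphisms and for $Q$. The real Koebe principle \cite[Theorem IV.3.1]{MS} also holds in this class: if $f^k|_T$ is a diffeomorphism and $\sum_{j<k}|f^j(T)|\le C$, then $f^k$ has bounded distortion on each interval whose image lies well inside $f^k(T)$.

Recall that $\dist(j\rho,\mathbb Z)\ge c/|j|$ for $j\ne0$, and that any $q_n+q_{n+1}$ consecutive points of an orbit of the rotation are $C/q_n$-dense. An interval $J=\varphi(J^0)$ has \emph{level $n$} if $|J^0|\asymp1/q_n$; the atoms of $\Pa_n$ are examples. By Theorem \ref{real}, intervals of level $n$ at distance $O(1/q_n)$ in the rotation coordinate have comparable lengths. Also $c^{k+1}\le|J'|/|J|\le C\theta^k$ whenever an interval $J'$ of level $n+k$ meets an interval $J$ of level $n$.

A \emph{branch of level $n$} is a map $f^k|_J$, where $J=\varphi(J^0)$ has level $n$, $0\le k\le Cq_n$, and
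$$\dist(J^0+j\rho,\mathbb Z)\ge c/q_n\qquad\text{for }0\le j<k .$$
We allow a branch to be preceded by $\psi$ and followed by $\phi$.

An increasing homeomorphism between intervals is \emph{$\eps$-regular} if its affine rescaling $[0,1]\to[0,1]$ is uniformly $C\eps$-close to a diffeomorphism $\chi$ of $[0,1]$ with $D\chi\ge c$, where $\chi$ is holomorphic and bounded by $C$ on a complex neighbourhood of fixed size. This property survives composition, inversion, and restriction to a subinterval of comparable length.

\begin{lemma}\label{branch}
In a bounded family, every branch of level $n$ has bounded distortion and is $S_n(f,r-1)$-regular. In a bounded analytic family it is $0$-regular.
\end{lemma}

The proof is given in Appendix \ref{appA}.

\subsection{Critical commuting pairs}
A \emph{pair} is $\zeta=(F,G)$, where $F(0)<0<G(0)$ and $F,G$ are increasing diffeomorphisms defined near the intervals $[0,G(0)^d]$ and $[F(0)^d,0]$ respectively. It acts by $\eta=F\circ Q$ on $[0,G(0)]$ and by $\xi=G\circ Q$ on $[F(0),0]$. It is \emph{normalized} if $G(0)=1$. It is \emph{commuting} if
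$$[\zeta]:=F\circ Q\circ G-G\circ Q\circ F$$
vanishes near $0$. A commuting pair induces a homeomorphism of the circle obtained by identifying the ends of $[F(0),G(0)]$, and so it has a rotation number.

The \emph{height} of a normalized commuting pair is the integer $a$ with $\eta^{a+1}(1)<0<\eta^a(1)$. With $\ell=\eta(0)$, the renormalization $\Rn\zeta$ is the pair that acts by
$$x\mapsto\ell^{-1}\eta^a\circ\xi(\ell x)\qquad\text{and}\qquad x\mapsto\ell^{-1}\eta(\ell x).$$
The sequence of heights of the pairs $\Rn^n\zeta$ and the rotation number determine each other.

For a circle map with a chart and for large $n$, let $\Rn^nf$ be the pair acting by $(f^{q_{n+1}}|_{I_n},f^{q_n}|_{I_{n+1}})$ in the coordinate $\phi/\ell_n$, where $\ell_n=\phi(f^{q_n}(0))$. Its components are rescalings of $\phi\circ f^{q_{n+1}-1}\circ\psi$ and $\phi\circ f^{q_n-1}\circ\psi$. These are branches of level $n$, even on intervals enlarged by a definite proportion.

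To define $d_0(\zeta,\zeta')$, extend each component by constants outside its interval and take the uniform distance. Let $X_\delta(\zeta)$ be the space of pairs of bounded holomorphic functions on the $\delta$-neighbourhoods of the two intervals of $\zeta$, with supremum norm $\|\cdot\|_\delta$.

A set of analytic pairs is \emph{bounded} if $|F(0)|$, $G(0)$, $DF$ and $DG$ are $\asymp1$ on the real intervals and $\|\zeta\|_\delta\le C$ for a fixed $\delta$. A \emph{bounded class} is a bounded set of normalized commuting pairs whose successive heights all lie in $\{1,\dots,B\}$. Its closure is $C^\omega$-compact, and on it $d_0$ is equivalent to the $C^0$ distance of \cite{GM}. So Theorem \ref{analytic} applies to bounded classes.

\begin{lemma}\label{order}
Suppose that two commuting pairs satisfy $\eta\le\eta'$ and $\xi\le\xi'$ on their common domains. Then their rotation numbers satisfy $\rho\le\rho'$. If both inequalities are strict and the pairs are analytic, they cannot have the same irrational rotation number.
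\end{lemma}

\begin{proof}
The two orbits of $0$ satisfy $x_k\le x_k'$ as long as their itineraries agree. At the first disagreement $x_k<0\le x'_k$, and this gives the first statement.

For the second, suppose that $h$ is a conjugacy fixing $0$. The closed set $\{h(x)\ge x\}$ contains $0$, and the dynamics maps it into $\{h(x)>x\}$. By minimality it is the whole interval. Applying this at the preimage of $0$ gives $h(0)>0$, which is absurd.
\end{proof}

\subsection{Glueing}
The next lemma is a linear version of the glueing procedure of \cite[Section 7]{GM}.

\begin{lemma}\label{glue}
Let $\zeta$ belong to a bounded class, or be a renormalization of a map in a bounded family. Let $\tilde\zeta$ lie in a bounded set of analytic pairs. Suppose that $d_0(\zeta,\tilde\zeta)\le\eps$, and that $|[\tilde\zeta]|\le\eps_1\le C\eps$ on a fixed disk about $0$. If $\eps$ is small, there is a commuting pair
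$$\zeta^\sharp=\tilde\zeta+\tau Z+O(\eps_1+\tau^2),\qquad|\tau|\le C\eps,$$
with the rotation number of $\zeta$. The estimate holds on complex neighbourhoods of fixed size, on which $Z$ is holomorphic and bounded, and $Z\ge c$ on the real intervals.
\end{lemma}

\begin{proof}
Write $\tilde\zeta=(F,G)$. The map $T=G\circ F^{-1}$ is univalent on a fixed disk about $F(0)$, and it sends $F(0)$ to $G(0)$. Use $T$ to glue the ends of a thin symmetric band around $[F(0),G(0)]$, and uniformize the resulting annulus. This gives a real holomorphic map $\Phi$ with $\Phi(0)=0$ and $\Phi\circ T=\Phi+1$. It is univalent on disks of fixed radius centred on the interval, and the image of the interval has length $1$. By Koebe's distortion theorem, $|D\Phi|\asymp1$ on a fixed neighbourhood. In the same way we find $\hat\Phi$ near $[F(0)^d,G(0)^d]$, with $\hat\Phi(F(0)^d)=0$, that conjugates $\hat T=Q\circ T\circ Q^{-1}$ to the unit translation.

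The functions $\Phi\circ G$ and $\Phi\circ F+1$ agree near $0$, so together they define a holomorphic function $\hat f$ near $[F(0)^d,G(0)^d]$. Near the left endpoint,
$$e:=\hat f\circ\hat T-\hat f-1=\Phi\circ F\circ\hat T-\Phi\circ G=O(\eps_1).$$
In the coordinate $\hat\Phi$, for a small fixed $\delta$ and $0<\Re z<1$, put
$$b(z)=\frac1{2i}\int_{-i\delta}^{i\delta}e(w)\cot\pi(w-z)\,dw .$$
By deforming the contour, $b$ continues to a fixed neighbourhood of $[0,1]$, where it is real-symmetric and $O(\eps_1)$. By the jump formula $b(z+1)-b(z)=e(z)$ near $0$.

Thus $\hat f_\tau=\hat f-b+\tau$ satisfies $\hat f_\tau\circ\hat T=\hat f_\tau+1$. This says exactly that
$$F_\tau=\Phi^{-1}\circ(\hat f_\tau-1),\qquad G_\tau=\Phi^{-1}\circ\hat f_\tau$$
is a commuting pair. It has the required expansion, with $Z=(1/D\Phi\circ F,\,1/D\Phi\circ G)$. For $\tau=C\eps$ it lies above $\zeta$, and for $\tau=-C\eps$ below. Its rotation number is that of the circle map $\hat f_\tau\circ Q\circ\Phi^{-1}$, which is continuous in $\tau$. Lemma \ref{order} now provides the value of $\tau$.
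\end{proof}

If $\tilde\zeta$ ranges over a bounded class, then $e=0$, and the circle maps $\hat f\circ Q\circ\Phi^{-1}$ form a bounded analytic family. In the coordinate $\Phi^{-1}$ they have the same return maps as the pairs. So Theorem \ref{real} and Lemma \ref{branch} apply to bounded classes.

\subsection{The renormalization operator}
Once the heights are fixed, the formula for $\Rn^N$ also makes sense for nearby pairs that do not commute.

\begin{lemma}\label{basic}
\begin{enumerate}
\item If $\K$ is a bounded class, so is $\bigcup_n\Rn^n\K$. The operator $\Rn$ is $d_0$-Lipschitz on pairs of equal height taken from $\K$ or from the renormalizations of a bounded family.
\item Given $\K$, there is $\delta_0>0$ with the following property. For every $\delta>0$, all large $N$ and all $\zeta\in\K$, the map $\Rn^N$ is holomorphic and uniformly bounded from a ball of definite radius about $\zeta$ in $X_\delta(\zeta)$ to $X_{\delta_0}(\Rn^N\zeta)$.
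\item There is a bounded class $\K_0$, with $\Rn\K_0\subset\K_0$, such that every bounded class $\K$ satisfies $\Rn^n\K\subset\K_0$ for all large $n$.
\end{enumerate}
\end{lemma}

\begin{proof}
Item (1) follows from Lemma \ref{branch}, since $\Rn$ composes a bounded number of uniformly Lipschitz maps.

For Item (2), look at the points where $F$ or $G$ is evaluated in the composition defining $\Rn^N\zeta(y)$. By Lemma \ref{branch}, as functions of $y$ they are holomorphic on a neighbourhood of fixed size $\delta_0$, with derivative $O(\theta^N)$. They map the real intervals into the intervals of $\zeta$. For large $N$ they therefore take values in the $\delta/2$-neighbourhoods, and this persists under small perturbations of $\zeta$.

For Item (3), apply Item (2) to the \emph{model class} formed by the renormalizations of the maps $f_\rho$. It realizes every sequence of heights. By Theorem \ref{analytic} and \eqref{two}, there is $\delta=\delta(\K)$ such that, as $n\to\infty$, the distance in $\|\cdot\|_\delta$ from $\Rn^n\zeta$ to the model pair with the same heights tends to $0$, uniformly in $\zeta\in\K$. After $N(\delta)$ further steps the two are close in $\|\cdot\|_{\delta_0}$. So $\K$ enters a fixed bounded class, and we take for $\K_0$ the union of the forward images of that class.
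\end{proof}

\section{Proof of Theorem \ref{D}}\label{contraction}

\subsection{Flatness of the topological classes}

\begin{lemma}\label{flat}
There are $\kappa\in(0,1]$ and, for each $\zeta\in\K_0$, a positive linear functional $\nu_\zeta$ with $\nu_\zeta(1)=1$, such that the following holds for every small $\delta$. If $\|v\|_\delta$ is small and $\zeta+v$ is a commuting pair, not necessarily normalized, with the rotation number of $\zeta$, then
$$|\nu_\zeta(v)|\le C_\delta\|v\|_\delta^{1+\kappa}.$$
\end{lemma}

We prove this in Appendix \ref{appB}. It allows us to interpolate and to extrapolate inside a topological class.

\begin{lemma}\label{line}
Let $\zeta\in\K_0$, and let $\zeta+v$ be a normalized commuting pair with the same rotation number. Let $t>0$, and suppose that $\eps=\max\{1,t\}\|v\|_\delta$ is small. Then there is a pair $\zeta^t$ with that rotation number, in a bounded class depending only on $\delta$, such that
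$$\|\zeta^t-\zeta-tv\|_{\delta'}\le Ct\|v\|_\delta\,\eps^\kappa,\qquad\delta'=\delta'(\delta).$$
\end{lemma}

\begin{proof}
The commutator depends holomorphically on the pair, and it vanishes at $\zeta$ and at $\zeta+v$. Hence $[\zeta+tv]=O(t\|v\|_\delta\eps)$ on a fixed disk. Lemma \ref{glue} gives
$$\zeta^\sharp=\zeta+tv+\tau Z+O(t\|v\|_\delta\eps),\qquad|\tau|\le Ct\|v\|_\delta .$$
Apply Lemma \ref{flat} to $v$ and to $\zeta^\sharp-\zeta$. Since $\nu_\zeta(Z)\ge c$, we find $|\tau|\le Ct\|v\|_\delta\eps^\kappa$. Normalizing $\zeta^\sharp$ changes it by an amount of the same order.
\end{proof}

\subsection{Contraction of small distances}

\begin{prop}\label{contract}
Given a bounded class $\K$, $\gamma<1$ and $\Lambda>\lambda$, there is $C$ such that
$$d_0(\Rn^n\zeta,\Rn^n\zeta')\le C\Lambda^nd_0(\zeta,\zeta')^\gamma$$
for all $n$ and all $\zeta,\zeta'\in\K$ with the same rotation number.
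\end{prop}

\begin{proof}
Call $\Lambda$ \emph{admissible} if the inequality holds for every $\K$ and every $\gamma<1$. By Lemma \ref{basic} it suffices to check $\K=\K_0$, and the Lipschitz constant of $\Rn$ on $\K_0$ is admissible. Let $\Lambda>\lambda$ be admissible, and put
$$\omega=\big(\lambda/\min\{1,\Lambda\}\big)^{1/2}<1 .$$
We claim that every number larger than $\omega^\kappa\Lambda$ is admissible. The infimum of the admissible numbers then cannot exceed $\lambda$, which is the proposition.

Fix $\gamma$ close to $1$. We write $x\lesssim y$ for $x\le Ce^{\eps(\gamma)n}y$, where $\eps(\gamma)\to0$ as $\gamma\to1$. We may assume that $n$ is large, and by Theorem \ref{analytic} that $d_0(\zeta,\zeta')$ is small. Put $\sigma=(\omega/\max\{1,\Lambda\})^n$, so that
$$\lambda^n/\sigma=(\omega\Lambda)^n\qquad\text{and}\qquad\Lambda^k\sigma\le\omega^n\quad(0\le k\le n).$$
Let $v=\zeta'-\zeta$. By \eqref{two}, we can choose $\delta$ so that $s:=\|v\|_\delta\le Cd_0(\zeta,\zeta')^\gamma$. If $s\ge\sigma$, Theorem \ref{analytic} gives the bound $C\lambda^n\le Cs(\omega\Lambda)^n$, and we are done.

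Otherwise put $t=s/\sigma<1$. Let $\hat\zeta=\zeta^{1/t}$ be the amplified pair given by Lemma \ref{line}, and let $D_k=\Rn^k\hat\zeta-\Rn^k\zeta$. Norms below are taken on small complex neighbourhoods that depend only on $\gamma$. Since $d_0(\hat\zeta,\zeta)\le C\sigma$, admissibility, Theorem \ref{analytic} and \eqref{two} give
$$\|D_k\|\lesssim\Lambda^k\sigma\quad(0\le k\le n),\qquad\|D_n\|\lesssim\lambda^n .$$
In particular all the $D_k$ are small. Let $M_0=\zeta'$. For $1\le k\le n$, let $M_k$ be given by Lemma \ref{line} applied to $\Rn^k\zeta$, $D_k$ and $t$. For all $k$, including $k=0$, we have
$$\|M_k-\Rn^k\zeta-tD_k\|\lesssim t\Lambda^k\sigma\omega^{\kappa n}=s\Lambda^k\omega^{\kappa n}.$$
One step of $\Rn$ is holomorphic, at the cost of shrinking the neighbourhood. By Taylor's formula,
$$\Rn(\Rn^k\zeta+tD_k)=\Rn^{k+1}\zeta+tD_{k+1}+O(t\|D_k\|^2).$$
Hence $d_0(\Rn M_k,M_{k+1})\lesssim s\Lambda^k\omega^{\kappa n}$. These two pairs have the same rotation number and lie in a bounded class. Using admissibility again and summing over $k$,
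$$d_0(\Rn^n\zeta',M_n)\lesssim n\,s^\gamma(\omega^\kappa\Lambda)^n .$$
Finally $d_0(M_n,\Rn^n\zeta)\le Ct\|D_n\|\lesssim t\lambda^n=s(\omega\Lambda)^n$. As $\gamma$ is arbitrarily close to $1$, the claim follows.
\end{proof}

\subsection{The shadowing sequence}
Fix $\gamma<1$. By Lemma \ref{branch}, on real neighbourhoods of its intervals $\Rn^kf$ is $CS_k(f,r-1)$-close to a pair $\tilde\zeta_k$ from a bounded set of analytic pairs. Since $\Rn^kf$ commutes on a fixed interval about $0$, \eqref{two} gives $|[\tilde\zeta_k]|\le CS_k(f,r-1)^\gamma$ on a fixed disk. For $k\ge k_0$, Lemma \ref{glue} followed by normalization yields pairs $\zeta_k$ in a bounded class, with the rotation number of $\Rn^kf$, such that
\begin{equation}\label{shadow}
d_0(\zeta_k,\Rn^kf)\le CS_k(f,r-1)^\gamma .
\end{equation}
As $S_k$ is non-increasing in $k$, the distance $d_0(\Rn\zeta_k,\zeta_{k+1})$ obeys the same bound. By Proposition \ref{contract},
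$$d_0(\zeta_n,\Rn^{n-k_0}\zeta_{k_0})\le C\sum_{k=k_0}^{n-1}\Lambda^{n-k}S_k(f,r-1)^{\gamma^2}.$$
By Theorem \ref{analytic}, $d_0(\Rn^{n-k_0}\zeta_{k_0},\Rn^nf_\rho)\le C\lambda^n$. Since $\gamma$ is arbitrary, Theorem \ref{D} is proved. \qed

\section{Regularity of the conjugacy}\label{regularity}

\begin{lemma}\label{taylor}
Let $J_n$ be nested intervals with $(x-c|J_n|,x+c|J_n|)\subset J_n$ and $c^{k+1}\le|J_{n+k}|/|J_n|\le C\theta^k$. Suppose that $u$ is $|J_n|^\alpha$-regular on $J_n$ for all $n$, where $\alpha>0$. Then for each $\alpha'\in(0,\alpha)$ there is a polynomial $P$, with $DP(x)>0$, such that
$$u(y)=P(y)+O(|y-x|^{1+\alpha'}).$$
If the hypotheses hold uniformly at all points of the circle, then $u$ is a $C^{1+\alpha'}$ diffeomorphism.
\end{lemma}

\begin{proof}
We may assume that $\alpha'$ is not an integer. Let $\chi_n$ be the analytic approximation of $u$ on $J_n$, and let $s_n=|u(J_n)|/|J_n|$. For large $n$ we have $s_{n+1}\asymp s_n\asymp D\chi_n(x)$. The difference $\chi_n-\chi_{n+1}$ is $O(s_n|J_n|^{1+\alpha})$ on $J_{n+1}$, and it is $O(s_n|J_n|)$ on a complex neighbourhood of comparable size. By \eqref{two} and Cauchy's estimates,
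$$|D^k(\chi_n-\chi_{n+1})|\le C_ks_n|J_n|^{1+\alpha'-k}\quad\text{on }J_{n+1}.$$
The case $k=1$ shows that $D\chi_n(x)$ has a positive limit, so $s_n\asymp1$.

Let $p=\lfloor\alpha'\rfloor+1$. Summing geometric series, for $k\le p$ the numbers $D^k\chi_n(x)$ converge with error $O(|J_n|^{1+\alpha'-k})$. Similarly $|D^{p+1}\chi_n|\le C|J_n|^{\alpha'-p}$ on $J_n$. The limits define $P$, and Taylor's formula for $\chi_n$ gives $|u-P|\le C|J_n|^{1+\alpha'}$ on $J_n$. The last assertion is Campanato's characterization of H\"older classes \cite{Ca}.
\end{proof}

Near $0$ consider the map
$$\hat h=\psi_g^{-1}\circ h\circ\psi_f=Q\circ\phi_g\circ h\circ\phi_f^{-1}\circ Q^{-1}.$$
If $h_n$ denotes the conjugacy from $\Rn^nf$ to $\Rn^ng$, then $Q\circ h_n\circ Q^{-1}$ is a linear rescaling of $\hat h$.

\begin{proof}[Proof of Proposition \ref{criterion}]
Write $\eps_n=m_n(f)^\alpha$. Fix a large $N$. The domain of $\Rn^nf$ is covered by the atoms of $\Pa_{n+N}$ that it contains. Each of them is the image of one of the two intervals on which $\Rn^{n+N}f$ acts, under a map $W$ consisting of a rescaling and a word of bounded length in the two maps of $\Rn^nf$. By Lemma \ref{branch}, $W$ has Lipschitz constant at most $C\theta^N\le1/2$.

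The corresponding map $W'$ for $g$ is $C\eps_n$-close to $W$, when both are extended by constants. Since $h_n\circ W=W'\circ h_{n+N}$, we get
$$\|h_n-\id\|\le C\eps_n+\tfrac12\|h_{n+N}-\id\|.$$
The sequence $\eps_n$ is non-increasing, so $\|h_n-\id\|\le C\eps_n$. Therefore $\hat h$ is $\eps_n$-regular on $Q\circ\phi_f(I_n\cup I_{n+1})$.

Now let $x=\varphi(t)$ be any point, and put $J_n=\varphi([t-c/q_n,t+c/q_n])$ with $c$ small. Let $k\ge0$ be the first integer such that $t-k\rho$ is within $2c/q_n$ of $\rho$ modulo $1$. Then $k\le Cq_n$, and $f^{-k}(J_n)\subset f(I_n\cup I_{n+1})$. By the minimality of $k$, the map $f^k\circ\psi_f$ is a branch of level $n$ onto $J_n$, and likewise for $g$. On $J_n$ we have
\begin{equation}\label{transport}
h=(g^k\circ\psi_g)\circ\hat h\circ(f^k\circ\psi_f)^{-1}.
\end{equation}
By Lemma \ref{branch}, $h$ is $\eps_n$-regular on $J_n$. Since $m_n(f)\le C|J_n|$, Lemma \ref{taylor} finishes the proof.
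\end{proof}

\section{Proof of Item (2) of Theorem \ref{B}}\label{examples}

Consider the $C^\infty$ circle diffeomorphisms $\Theta$ that fix $0$ and are such that $f_\rho\circ\Theta$ is $C^\infty$ conjugate to $f_\rho$. Let $\mathcal Y$ be the closure of this set among the $C^r$ diffeomorphisms. It is a Baire space. For $\Theta\in\mathcal Y$, the map $f_\rho\circ\Theta$ is a $C^r$ critical circle map with rotation number $\rho$. The conjugacy $h_\Theta$ from $f_\rho$ to it depends continuously on $\Theta$ in the uniform topology.

Fix a non-integer $s>1+\alpha(\rho,r)$ and a number $A$. The set $\{\Theta:\|h_\Theta\|_{C^s}\le A\}$ is closed. It suffices to prove that it has empty interior, since Baire's theorem then gives a $\Theta$ that lies outside countably many such sets.

Suppose not. Take $\Theta$ in the interior such that $g=f_\rho\circ\Theta$ is $C^\infty$ conjugate to $f_\rho$. Let $n$ be large and $q=q_n+q_{n+1}$. The points $j\rho$, $|j|\le q$, are $c/q_n$-separated. So the shortest atom of $\Pa_n(g)$ contains an interval $J$ of level $n$ whose iterates $J_j=g^j(J)$, $|j|\le q$, are pairwise disjoint and stay at distance at least $c/q_n$ from $0$ in the rotation coordinate. In the notation of \eqref{comparable},
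$$|J|\asymp m_n,\qquad\sum_{0\le j<q}|J_j|^{r-1}\asymp S_n\asymp\sum_{-q\le j<0}|J_j|^{r-1}.$$
We can therefore choose numbers $t_j$ with
$$t_0=S_n/n,\qquad t_{\pm q}=0,\qquad|t_{j+1}-t_j|\le C|J_j|^{r-1}/n .$$

Fix a non-zero smooth vector field with compact support in $(0,1)$, and let $Z^t$ be its flow, transported affinely to $J$. Define $\Gamma=g^j\circ Z^{t_j}\circ g^{-j}$ on $J_j$, and $\Gamma=\id$ elsewhere. Then $\Gamma\circ g\circ\Gamma^{-1}=g\circ\Xi$, where
$$\Xi=g^j\circ Z^{t_{j+1}-t_j}\circ g^{-j}\ \text{ on }J_j\quad(-q\le j<q),\qquad\Xi=\id\ \text{ elsewhere}.$$
By Lemma \ref{branch} applied to $f_\rho$, the affine rescalings of the maps $g^j|_J$ and of their inverses are bounded in every $C^k$ norm. Hence
$$\|\Xi-\id\|_{C^r}\le C\max_j|t_{j+1}-t_j|\,|J_j|^{1-r}\le C/n .$$
So $\Theta\circ\Xi\in\mathcal Y$ tends to $\Theta$. Its conjugacy is $\Gamma\circ h_\Theta$, and therefore $\|\Gamma\|_{C^s}$ stays bounded.

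On the other hand, $\Gamma-\id$ is flat at the ends of $J$, and its maximum on $J$ is at least $ct_0|J|$. By Taylor's formula,
$$\|\Gamma\|_{C^s}\ge c\,S_n\,m_n^{1-s}/n .$$
This is unbounded because $s-1>\alpha(\rho,r)$. The contradiction completes the proof of Theorem \ref{B}. \qed

\section{Proof of Theorem \ref{C}}\label{classification}

\subsection{The linearized operator}
Let $\sh$ be the shift on $\Sigma=\{1,\dots,B\}^{\mathbb Z}$. Given $\ba=(a_i)\in\Sigma$, renormalize $n$ times a model pair with heights $a_{-n},a_{-n+1},\dots$. By Theorem \ref{analytic} the results converge to a pair $\zeta_\ba=(F_\ba,G_\ba)$. These pairs form a bounded class, they depend continuously on $\ba$, and $\Rn\zeta_\ba=\zeta_{\sh\ba}$.

Rescaling linearly the interval of $G_\ba$, we regard variations of $\zeta_\ba$ as pairs of functions near $[0,1]$. Let $X$ be the real Hilbert space of pairs of real-symmetric, square-integrable holomorphic functions on the $\delta$-neighbourhood of $[0,1]$, the second of which vanishes at $0$. By Lemma \ref{basic}(2), for a small $\delta$ and a large $N$ the maps
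$$z\longmapsto\Rn^N(\zeta_\ba+z)-\zeta_{\sh^N\ba}$$
are analytic on a fixed ball of $X$, and their values are uniformly bounded on the $2\delta$-neighbourhood. Their derivatives $L_\ba$ at $0$ are therefore compact, with singular values that decay exponentially, uniformly in $\ba$.

Write $L_n=L_{\sh^{nN}\ba}$ and $L_{m,n}=L_{n-1}\cdots L_m$. We apply the multiplicative ergodic theorem \cite{LL,GQ}, in its usual tempered form, over $\sh^N$. For almost every $\ba$, with respect to any invariant probability, it gives exponents $\chi_1>\chi_2>\cdots$ and finite-dimensional equivariant spaces $E_n(\chi_i)$. For each real $\chi$, the sum of the spaces with $\chi_i>\chi$ has an equivariant complement $V_n^\chi$. For every $\eps>0$ and $0\le m\le n$,
\begin{equation}\label{oseledets}
\big\|(L_{m,n}|_{E_m(\chi_i)})^{\pm1}\big\|\le C_\eps e^{\pm\chi_i(n-m)+\eps n},\qquad
\big\|L_{m,n}|_{V_m^\chi}\big\|\le C_\eps e^{\chi(n-m)+\eps n},
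\end{equation}
and the associated projections at time $n$ have norm at most $C_\eps e^{\eps n}$. By the decay of the singular values, the $j$-th exponent, counted with multiplicity, is at most $C-cj$.

We need two more limits. Let $\ell_n^*=\prod_{0\le i<nN}F_{\sh^i\ba}(0)$, and define $m_k$ for pairs as for circle maps. Every atom of $\Pa_n$ other than $I_n$ and $I_{n+1}$ is the image under a branch of $Q\circ\phi(I_n)$ or $Q\circ\phi(I_{n+1})$. Bounded distortion and Theorem \ref{real} then give $m_{n+k}(f)\asymp m_n(f)\,m_k(\Rn^nf)$, and likewise for pairs. By the theorems of Birkhoff and Kingman, for almost every $\ba$ there are $\beta,\mu>0$ with
\begin{equation}\label{rates}
|\ell_n^*|^d=e^{-\beta n+o(n)},\qquad m_{nN}(\zeta_\ba)=e^{-\mu n+o(n)}.
\end{equation}

Call $\ba$ \emph{regular} if all of the above holds. Let $\mathcal E$ be the set of $\rho$ such that, for some $B$ and $n_0$, the heights of $\Rn^{n_0}f_\rho$ form the forward half of a regular sequence. Passing to natural extensions, we see that $\mathcal E$ has full measure for every Gauss-invariant probability on the numbers of bounded type. Periodic measures give the quadratic irrationals.

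Fix $\rho\in\mathcal E$, with its $n_0$ and $\ba$. After glueing, Theorem \ref{B} shows that $\Rn^{n_0}f_\rho$ and $\zeta_\ba$ are bi-Lipschitz conjugate. Hence $m_{n_0+nN}=e^{-\mu n+o(n)}$.

We write $u=O[\chi]$ if $\|u_n\|\le C_\eps e^{(\chi+\eps)n}$ for every $\eps>0$. If $e=O[\chi]$, the equation
\begin{equation}\label{linear}
u_{n+1}=L_nu_n+e_n
\end{equation}
has a solution $\mathcal G_\chi e=O[\chi]$. It is given by variation of constants, summing forward from $0$ in $V^\chi$ and backward from $\infty$ in the remaining spaces. By \eqref{oseledets}, any solution $u=O[\chi']$ with $\chi'\ge\chi$ then has the form
\begin{equation}\label{expansion}
u_n=\sum_{\chi<\chi_i\le\chi'}L_{0,n}v_i+O[\chi],\qquad v_i\in E_0(\chi_i),
\end{equation}
with uniquely determined $v_i$.

\subsection{Asymptotic coefficients}
Since $\alpha(\rho,r)\to\infty$ as $r\to\infty$, we may assume that $r$ is finite. Fix $\vartheta$ with $-\mu\,\alpha(\rho,r)<\vartheta<0$, and let $f$ be a $C^r$ map with a chart.

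Take the pairs \eqref{shadow} with $\gamma$ close to $1$, and apply to them a fixed large power of $\Rn^N$. By \eqref{two}, Lemma \ref{basic}(2) and Theorem \ref{D}, we obtain an exponentially decaying sequence $z_n=z_n(f)\in X$ such that
$$d_0(\zeta_{\sh^{nN}\ba}+z_n,\Rn^{n_0+nN}f)=O[\vartheta],\qquad z_{n+1}=L_nz_n+\mathcal N_n(z_n)+O[\vartheta].$$
Finitely many initial terms are arbitrary. Here $\mathcal N_n$ is the nonlinear part of the operator, cut off outside a small ball, so that
$$\|\mathcal N_n(z)-\mathcal N_n(z')\|\le C(\|z\|+\|z'\|)\|z-z'\|.$$
The same use of \eqref{two} and Lemma \ref{basic}(2) shows that, for $\chi\ge\vartheta$,
\begin{equation}\label{norms}
z(f)-z(g)=O[\chi]\iff d_0(\Rn^{n_0+nN}f,\Rn^{n_0+nN}g)=O[\chi].
\end{equation}
In particular $z(f)$ is well defined up to $O[\vartheta]$. All estimates are uniform on bounded families, by \eqref{comparable}.

Choose $0>\omega_0>\omega_1>\cdots\to-\infty$, containing all the negative exponents, with $\omega_{k+1}\ge\omega_k+\omega_0$. Put $E_0(\omega_k)=\{0\}$ if $\omega_k$ is not an exponent. If $z=O[\chi]$ with $\chi<0$, then \eqref{expansion} gives $z=O[\max\{2\chi,\vartheta,\omega_0\}]$. By iteration, $z=O[\max\{\vartheta,\omega_0\}]$.

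We now define vectors $\J_k(f)\in E_0(\omega_k)$, for $\omega_k>\vartheta$, together with sequences $y^k$ that depend only on $\J_0,\dots,\J_{k-1}$ and satisfy $z=y^k+O[\max\{\omega_k,\vartheta\}]$. Start with $y^0=0$. Given $y^k$, with $\omega_k>\vartheta$, put
$$e_n=L_ny_n^k+\mathcal N_n(y_n^k)-y_{n+1}^k=O[\omega_k].$$
The sequence $u=z-y^k-\mathcal G_{\omega_k}e$ is $O[\omega_k]$. It solves \eqref{linear} with a forcing term that is $O[\max\{\omega_k+\omega_0,\vartheta\}]$. By \eqref{expansion} there is a unique $\J_k\in E_0(\omega_k)$ with
$$u_n=L_{0,n}\J_k+O[\max\{\omega_{k+1},\vartheta\}].$$
Set $y_n^{k+1}=y_n^k+(\mathcal G_{\omega_k}e)_n+L_{0,n}\J_k$. The vectors $\J_k$ depend on $f$ and its chart, but not on the choice of $z$, $\vartheta$ or $r$.

By construction, if $\omega_k>\vartheta$ and $\J_i(f)=\J_i(g)$ for $i<k$, then
\begin{equation}\label{leading}
z_n(f)-z_n(g)=L_{0,n}\big(\J_k(f)-\J_k(g)\big)+O[\max\{\omega_{k+1},\vartheta\}].
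\end{equation}
Hence, for $\vartheta<\chi<0$,
\begin{equation}\label{iff}
z(f)-z(g)=O[\chi]\iff\J_k(f)=\J_k(g)\ \text{ whenever }\omega_k>\chi .
\end{equation}

The $\J_k$ are continuous under uniform convergence of maps and charts in a bounded family. Indeed, $\J_k$ is the limit of $L_{0,n}^{-1}$ applied to the $E_n(\omega_k)$-component of $u_n$, and the convergence is uniform on the family. Each term of $y^k$ and of $\mathcal G_{\omega_k}e$ depends continuously on the earlier $\J_i$, by dominated convergence. And if $f^i\to f$, then $\limsup_i\|z_n(f^i)-z_n(f)\|=O[\vartheta]$, which is negligible because $\vartheta<\omega_k$.

\subsection{Changes of chart}
Let $P$ be a polynomial with $P(0)=0$ and $DP(0)>0$. It defines a new chart
$$\phi_P=Q^{-1}\circ P\circ Q\circ\phi,\qquad\psi_P=\psi\circ P^{-1}.$$
A linear $P$ does not change $\Rn^nf$. If $P(y)=y+by^{p+1}+O(y^{p+2})$ with $p\ge1$, then $\Rn^nf$ is conjugated by
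$$x\longmapsto x+b\,\ell_n^{dp}\,U_p(x)+O\big(\ell_n^{d(p+1)}\big),\qquad U_p(x)=(x^{dp+1}-x)/d .$$

Let $e_n^p\in X$ be the variation of $\zeta_{\sh^{nN}\ba}$ under conjugation by the flow of $U_p$. It is not zero. Otherwise the vector field $U_p$ would be invariant under the pair, and it would vanish on the infinite orbit of $0$. By compactness $\|e_n^p\|\asymp1$. Since renormalization commutes with conjugation,
$$L_{0,n}e_0^p=(\ell_n^*)^{dp}e_n^p .$$
By \eqref{rates}, $-p\beta$ is therefore an exponent, say $\omega_{k(p)}$, and the component $\bar e^p$ of $e_0^p$ in $E_0(\omega_{k(p)})$ is not zero.

The ratio $\ell_{n+1}/\ell_n$ is the value at $0$ of the first component of $\Rn^nf$. Hence $\ell_{n_0+nN}/\ell_n^*$ converges exponentially fast to some $c_f\ne0$, which depends continuously on the map and its chart. Suppose that $-p\beta>\vartheta$. The change of chart then alters $z_n$ by $bc_f^{dp}L_{0,n}e_0^p+O[\chi]$ for some $\chi<-p\beta$. By \eqref{leading} and \eqref{iff},
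\begin{equation}\label{shift}
\J_i\ \text{ is unchanged for }i<k(p),\qquad\J_{k(p)}\ \text{ changes by }\ bc_f^{dp}\,\bar e^p .
\end{equation}
If instead $-p\beta\le\vartheta$, the change is $O[\vartheta]$, and no $\J_i$ with $\omega_i>\vartheta$ is affected.

Call a chart \emph{normal} if $\J_{k(p)}$ is orthogonal to $\bar e^p$ for every $p$ with $-p\beta>\vartheta$. By \eqref{shift}, successive changes with $p=1,2,\dots$ turn any chart into a normal one. Their coefficients are bounded and continuous on bounded families.

\subsection{The invariants}
Give $f$ and $g$ normal charts, and let $\vartheta<-\mu\alpha<0$. We claim that
\begin{equation}\label{claim}
\reg(f,g)\ge\alpha\iff\J_k(f)=\J_k(g)\ \text{ whenever }\omega_k>-\mu\alpha .
\end{equation}

Assume the right-hand side. By \eqref{iff}, \eqref{norms} and Lemma \ref{basic}(1), we have $d_0(\Rn^nf,\Rn^ng)=O(m_n^{\alpha'})$ for every $\alpha'<\alpha$. Proposition \ref{criterion} gives $\reg(f,g)\ge\alpha$.

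Conversely, assume that $\reg(f,g)\ge\alpha$. Take $\alpha''<\alpha'<\alpha$. For a small $c$, let
$$\hat J_n=\psi_f^{-1}\circ\varphi\big([\rho-c/q_n,\rho+c/q_n]\big).$$
Choose $k<q_n+q_{n+1}$ such that $f^{k+1}(0)$ is an endpoint of the shortest atom of $\Pa_n$. Then $f^k\circ\psi_f$ is a branch of level $n$ on $\hat J_n$, and its image has length comparable to $m_n$. On that image $h$ is $m_n^{\alpha'}$-regular, by Taylor's formula. Since $S_n=O(m_n^{\alpha'})$, Lemma \ref{branch} and \eqref{transport} show that $\hat h$ is $m_n^{\alpha'}$-regular on $\hat J_n$.

We have $|\hat J_n|\asymp|\ell_n|^d$. So by \eqref{rates} and Lemma \ref{taylor} there is a polynomial $P$ with
$$\hat h(y)=P(y)+O\big(|y|^{1+\alpha''\mu/\beta}\big).$$
Replace the chart of $f$ by $(\phi_P,\psi_P)$. Along the levels $n_0+nN$, the maps $Q\circ h_n\circ Q^{-1}$ now differ from the identity by $O[-\mu\alpha'']$. They conjugate $(Q\circ F,Q\circ G)$ for $f$ to the same maps for $g$. Hence the $d$-th powers of the components of $\zeta_{\sh^{nN}\ba}+z_n(f)$ and $\zeta_{\sh^{nN}\ba}+z_n(g)$ differ by $O[-\mu\alpha'']$ on the real intervals.

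By \eqref{two}, this bound extends to thin complex neighbourhoods, with an arbitrarily small loss in the exponent. On the boundaries of these neighbourhoods the components are bounded away from $0$ and their ratio tends to $1$. So the same bound holds there for the difference of the components themselves, and it holds inside by the maximum principle.

By \eqref{norms} and \eqref{iff}, the new vectors $\J_k(f)$ equal $\J_k(g)$ whenever $\omega_k>-\mu\alpha''$. In particular both charts of $f$ satisfy the orthogonality condition for all $p$ with $p\beta<\mu\alpha''$. By \eqref{shift} and induction on $p$, the coefficients of $y^{p+1}$ in $P$ vanish for these $p$. So the change of chart did not alter the vectors $\J_k(f)$ with $\omega_k>-\mu\alpha''$. Letting $\alpha''\to\alpha$ proves \eqref{claim}.

Taking $g=f$ in \eqref{claim}, we see that the $\J_k$ do not depend on the choice of normal chart. Let the $\mathcal I_j$ be their coordinates in fixed bases, and attach to each coordinate of $\J_k$ the number $\alpha_j=-\omega_k/\mu$. The bound on the exponents gives $\alpha_j\ge cj$. Letting $\vartheta$ decrease to $-\mu\,\alpha(\rho,r)$ in \eqref{claim} proves Item (2). The $\mathcal I_j$ are continuous on bounded families, since charts have uniformly convergent subsequences.

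It remains to discard the superfluous invariants. As in \cite[Section 6.1]{GM}, any $C^r$ map with rotation number $\rho$ can be written as $\Psi_1\circ f_\rho\circ\Psi_2$, with $C^r$ circle diffeomorphisms $\Psi_1,\Psi_2$. Convolve both with the heat kernel, and add constants to restore the critical point and the rotation number. This approximates the map by real-analytic ones within a bounded $C^r$ family. So an invariant that is constant on the real-analytic maps is constant everywhere, and we delete it from the list. Theorem \ref{C} is proved. \qed

\section{Concluding remarks}\label{final}

The natural completion of Theorem \ref{B} would be the equality $\alpha^*(\rho,3)=\alpha(\rho,3)$ for every $\rho$ of bounded type. For $\rho\in\mathcal E$ it is equivalent to $\alpha_1\ge\alpha(\rho,3)$. This is a quantitative statement about the stable spectrum of renormalization, and we have not been able to decide it.

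We also do not know whether the sequence $(\alpha_j)$ is always infinite, or even non-empty. The computations in \cite{LP} suggest that $\alpha_1<1$ for cubic maps with golden mean rotation number. If the sequence were empty for some $\rho$, any two $C^\infty$ critical circle maps with that rotation number would be $C^\infty$ conjugate.

Finally, the proof of Theorem \ref{C} uses Lyapunov regularity. It is open whether the theorem holds for every rotation number of bounded type, or for Lebesgue almost every rotation number.

\appendix

\section{Proof of Lemma \ref{branch}}\label{appA}

We may assume that $n$ is large, since for bounded $n$ a branch is a composition of boundedly many diffeomorphisms with uniform bounds. Whenever $f^j(J)$ lies in the domain of the chart, split $f$ into its three factors. Let $u_1,\dots,u_p$ be the affine rescalings to $[0,1]$ of all the factors of the branch, and let $K_i$ be their original domains. Put $\tau_i=|K_i|/\dist(K_i,0)$ if the factor is $Q$, and $\tau_i=|K_i|$ otherwise. Write $S=S_n(f,r-1)$.

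The intervals $f^j(J)$ have level $n$ and bounded overlap. So the sum of $|K_i|^{r-1}$ over the factors other than $Q$ is at most $CS$. Group the factors $Q$ according to the integer $l$ for which $\dist(J^0+j\rho,\mathbb Z)\asymp2^l/q_n$. There are $O(n)$ groups. By Theorem \ref{real}, in each group $\sum\tau_i\le C$ and $\max\tau_i\le C2^{-cl}$. Therefore
$$\sum\tau_i\le Cn,\qquad\sum\tau_i^2\le C .$$
Enlarge $J^0$ by $c/2q_n$ on both sides. The Koebe principle then shows that all the compositions $u_j\circ\dots\circ u_i$ have derivative $\asymp1$. In particular the branch has bounded distortion.

Let $\tilde u_i=u_i$ if the factor is $Q$ or if the family is analytic. Otherwise let $\tilde u_i$ be the Taylor polynomial of $u_i$ at $0$ of degree $\lceil r\rceil-1$, rescaled so as to fix $1$. Then $\sum\|u_i-\tilde u_i\|_{C^1}\le CS$, and $|D\log Du_i|\le C\tau_i$. On a fixed complex neighbourhood of $[0,1]$, each $\tilde u_i$ is holomorphic and locally univalent, with Schwarzian derivative $|\mathcal S\tilde u_i|\le C\tau_i^2$.

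Put $U_j=u_j\circ\dots\circ u_1$ and $\tilde U_j=\tilde u_j\circ\dots\circ\tilde u_1$. Telescoping gives $\|U_j-\tilde U_j\|_{C^0}\le CS$, and the chain rule then gives
$$|\log D\tilde U_j-\log DU_j|\le CnS\le C .$$
Thus $A^{-1}\le D\tilde U_j\le A$ on $[0,1]$, for a uniform $A$.

We show by induction that, for a small uniform $\delta$, the map $\tilde U_j$ is holomorphic on the $\delta$-neighbourhood of $[0,1]$ with $0<|D\tilde U_j|\le2A$. If this holds for the indices below $j$, then $\tilde U_j$ is holomorphic and locally univalent there, and
$$|\mathcal S\tilde U_j|\le4A^2C\sum\tau_i^2\le C_1,$$
with $C_1$ independent of $\delta$. The function $w=(D\tilde U_j)^{-1/2}$ satisfies $w''+\frac12(\mathcal S\tilde U_j)w=0$, and $w\asymp1$ on $[0,1]$. Hence $w''$, and therefore $w'$, is bounded on $[0,1]$. The equation then gives $|w(z)-w(x)|\le C_2\delta$ for $x\in[0,1]$ and $|z-x|<\delta$, with $C_2$ independent of $\delta$. For small $\delta$ this closes the induction, and $\tilde U_p$ is the required approximation. \qed

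\section{Proof of Lemma \ref{flat}}\label{appB}

Let $Y_n$ be the disjoint union of the two intervals of $\Rn^n\zeta$. Differentiate at $\Rn^m\zeta$ the compositions that define $\Rn^{n-m}$, keeping the scaling factor frozen and dropping its sign. We obtain operators
$$\mathcal L_{m,n}u=\sum_iw_i\,u\circ g_i,\qquad w_i>0,$$
from functions on $Y_m$ to functions on $Y_n$, with $\mathcal L_{0,n}=\mathcal L_{m,n}\mathcal L_{0,m}$. There is one term for each letter of the composition. The point $g_i(y)$ is where that letter is evaluated, and $w_i$ is a quotient of derivatives of two branches. By Lemma \ref{branch}, uniformly on $\K_0$,
$$|D\log w_i|\le C,\qquad|Dg_i|\le C\theta^{n-m}.$$

Put $b_n=\mathcal L_{0,n}1$ and $A_n=\mathcal L_{0,n}v/b_n$. Then $|D\log b_n|\le C$, and
$$A_n=\sum_ip_i\,A_m\circ g_i,\qquad p_i=\frac{w_i\,b_m\circ g_i}{b_n},\qquad\sum_ip_i=1,\qquad|D\log p_i|\le C .$$
In particular the convex hulls of the ranges of the $A_n$ are nested. Let $o_n=\osc_{Y_n}A_n$ and $l_n=\sup|DA_n|$. Differentiating,
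$$l_n\le C\theta^{n-m}l_m+Co_m .$$
For $y,y'$ in the same component of $Y_n$ we have $p_i(y)\ge cp_i(y')$. So the oscillation of $A_n$ on each component is at most $(1-c)o_m+C\theta^{n-m}l_m$.

To compare the two components we take one more step. The weights of $\mathcal L_{n,n+1}$ are $\asymp1$. Both of its components involve the first component of $Y_n$, and the second involves nothing else. It follows that, for every $n$, the size of $b_n$ on the second component is at most $C$ times its size on the first. Consequently every value of $A_{n+1}$ is an average that gives a definite weight to values of $A_n$ on the first component. Thus, for any $N$,
$$o_{m+N+1}\le(1-c')o_m+C\theta^Nl_m,\qquad l_{m+N+1}\le C\theta^Nl_m+Co_m,$$
with $c'$ and $C$ independent of $N$. For large $N$ and a suitable small $\eps_0>0$, the quantity $o_m+\eps_0l_m$ contracts by a fixed factor every $N+1$ steps. Therefore
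$$A_n=\nu_\zeta(v)+O(\theta_1^n\|v\|_{C^1}),$$
where $\theta_1<1$ depends only on $\K_0$, and $\nu_\zeta$ is a positive linear functional with $\nu_\zeta(1)=1$.

Let $\eps=\|v\|_\delta$. Let $W$ be either of the two words in $\eta,\xi$ that give $\Rn^n\zeta$ before rescaling, and let $W_v$ be the same word for $\zeta+v$. The length of $W$ and the derivatives of all its subwords grow at most exponentially in $n$, at a rate depending only on $\K_0$. Applying Taylor's formula letter by letter, we find $K=K(\K_0)>1$ such that, if $K^n\eps$ is small,
$$W_v-W=\varpi A_n+O(K^n\eps^2).$$
Here $\varpi$ is the first variation of $W$ for $v=1$. It is at least $1$, which is the contribution of the last letter.

If $|\nu_\zeta(v)|$ exceeded $C_\delta(\theta_1^n\eps+K^n\eps^2)$, both differences $W_v-W$ would have the same strict sign everywhere. This contradicts Lemma \ref{order}, applied to the return maps of level $n$. Choosing $n$ with $K^n\asymp\eps^{-1/2}$ proves the lemma, with $\kappa=\frac12\min\{1,\log(1/\theta_1)/\log K\}$. \qed

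\end{document}
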